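\documentclass[a4paper,11pt]{amsart}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{amssymb,mathtools}
\usepackage{tikz-cd}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{subsection}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}

\newcommand{\ie}{i.e.\ }
\newcommand{\cf}{cf.\ }
\renewcommand{\mod}{\mathrm{mod}\,}
\newcommand{\sg}{\mathrm{sg}\,}
\newcommand{\per}{\mathrm{per}\,}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\sHom}{\mathrm{Hom}_{\mathrm{sg}}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\frk}{\mathrm{frk}\,}
\newcommand{\C}{\mathbb{C}}
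\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ten}{\otimes}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\hce}{\widehat{\mathcal{E}}}
\newcommand{\ci}{\mathcal{I}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[The representation type of Gorenstein singularities]{Calabi--Yau duality and the representation type\\ of Gorenstein singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Cohen--Macaulay representation type of all complex Gorenstein isolated singularities of dimension at least two. It is known that the simple singularities have finite type, and that the simple elliptic singularities, the cusps and the hypersurfaces of type $T_{pqr}$ are tame. We prove that all the others are wild.
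The main tool is the Calabi--Yau duality of the singularity category. We use it to show that the stable cohomology algebra of a Gorenstein local ring which is not a hypersurface is a split square-zero extension of its Yoneda algebra. In dimension at least three, the square-zero ideal produces a wild family of modules.
We also prove that a normal surface singularity, Gorenstein or not, is wild unless it is log canonical. These results confirm the conjectures of Drozd, Greuel and Kashuba on normal surface singularities and on isolated hypersurface singularities. Finally, we deduce that a complete complex Gorenstein local ring of countable Cohen--Macaulay type is a hypersurface.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Calabi--Yau duality is one of the basic tools in the representation theory of Gorenstein rings. Let $R$ be a complete Gorenstein local algebra of Krull dimension $d$ over its residue field $k$. The stable category of its maximal Cohen--Macaulay (=MCM) modules is equivalent \cite{Buchweitz21} to the {\em singularity category}
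\[
\sg R=\mathcal{D}^b(\mod R)/\per R \: .
\]
For an isolated singularity, Auslander \cite{Auslander78} showed that this category is $(d-1)$-Calabi--Yau. Hanihara--Liu \cite{HaniharaLiu25} lifted his duality to the dg enhancement, more generally for symmetric orders. In characteristic $0$, they deduced that $\sg R$ is a generalized cluster category as soon as it has a $(d-1)$-cluster-tilting object.

In this article, we apply the duality to a question which makes sense with or without cluster-tilting objects: for which $R$ can the objects of $\sg R$ be classified? Recall that $R$ has {\em finite type} if it has only finitely many indecomposable MCM modules. It is {\em tame} if there are infinitely many, but those of any given rank lie in one-parameter families. It is {\em wild} if their classification contains that of the finite-dimensional modules over every finitely generated algebra, \cf section~\ref{ss:type}.

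Suppose that $k=\C$. The Gorenstein singularities of finite type are the simple hypersurface singularities \cite{Herzog78, Knoerrer87, BGS87}. The boundary between tame and wild is known for artinian rings \cite{Drozd72} and for reduced curves \cite{DrozdGreuel93}. In higher dimension, Kahn \cite{Kahn89} and Drozd--Greuel--Kashuba \cite{DGK03} found two classes of tame singularities. These are the log canonical surface singularities other than the quotient singularities, and the hypersurfaces of type $T_{pqr}$. Drozd--Greuel--Kashuba conjectured that the remaining surface and hypersurface singularities of infinite type are wild. Our aim is to prove this for isolated singularities, and to settle the question for all Gorenstein isolated singularities, whatever their codimension.

The first main result concerns the graded algebras
\[
\ce=\bigoplus_{n\geq 0}\Ext^n_R(k,k) \quad\mbox{and}\quad \hce=\bigoplus_{n\in\Z}\Hom_{\sg R}(k,\Si^n k) \: .
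\]

\begin{thmx}[see Theorem~\ref{thm:structure} for details] \label{thm:A}
Let $R$ be a Gorenstein local ring of dimension $d$ which is not a hypersurface. Then we have $\hce=\ce\oplus\ci$ for a two-sided ideal $\ci$ with $\ci^2=0$. Calabi--Yau duality identifies $\ci^n$ with the dual of $\ce^{d-1-n}$.
\end{thmx}

Such a decomposition was obtained by Avramov--Veliche \cite{AvramovVeliche07} when the algebra $\ce$ has depth at least two, \cf also \cite{Ferraro19}. It is modelled on a theorem of Benson--Carlson \cite{BensonCarlson92} on the Tate cohomology of finite groups. We need no hypothesis on the depth. By Theorem~\ref{thm:A}, the residue field has a space $\ci^1$ of self-extensions which exist only in the singularity category. This space has dimension one if $d=2$, and dimension at least five if $d\geq 3$. We prove that passing to the cone of a matrix of such extensions loses no information. This gives the following result, in which the singularity need not be isolated and $k$ may be any infinite field.

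\begin{thmx}[=Theorem~\ref{thm:nonhypersurface}] \label{thm:B}
A Gorenstein local ring of dimension at least three is a hypersurface or is wild.
\end{thmx}

The bound on the dimension is sharp, since there are tame cusp singularities of any codimension. Surfaces require a different method. We pass to a finite cover of the link with large first Betti number and deform a general line bundle on a resolution of this cover. The Gorenstein property plays no role here.

\begin{thmx}[=Theorem~\ref{thm:surfaces}] \label{thm:C}
A complex normal surface singularity which is not log canonical is wild.
\end{thmx}

We treat hypersurfaces of corank at least four directly in Proposition~\ref{prop:corank}. Kn\"orrer's functors reduce those of smaller corank to surfaces. Altogether, we obtain the following classification, of which parts~a) and b) are the known results quoted above.

\begin{thmx}[=Theorem~\ref{thm:trichotomy}] \label{thm:D}
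Let $R$ be a complex Gorenstein isolated singularity of dimension $d\geq 2$.
\begin{itemize}
\item[a)] If $R$ is a simple hypersurface singularity, then it has finite type.
\item[b)] If $R$ is a simple elliptic or cusp surface singularity, or a hypersurface of type $T_{pqr}$, then it is tame.
\item[c)] In all other cases, the ring $R$ is wild.
\end{itemize}
\end{thmx}

Let us compare Theorems~\ref{thm:B}, \ref{thm:C} and \ref{thm:D} with the closest earlier results known to us. Drozd--Greuel--Kashuba \cite{DGK03} proved Theorem~\ref{thm:C} for minimally elliptic singularities. Fern\'andez de Bobadilla--Romano-Vel\'azquez \cite{BobadillaRomano} treated Gorenstein normal surface singularities, for which they constructed families of indecomposable modules of unbounded dimension. Crabbe--Leuschke \cite{CrabbeLeuschke11}, extending work of Bondarenko, showed that hypersurfaces of dimension at least two and multiplicity at least four are wild. Faenzi--Pons-Llopis \cite{FaenziPonsLlopis21} solved the analogous problem for graded modules over the coordinate rings of reduced arithmetically Cohen--Macaulay projective schemes which are not cones. Our rings are not assumed to be graded, and we assume nothing about their tangent cones.

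Buchweitz--Greuel--Schreyer \cite{BGS87} classified the hypersurfaces of {\em countable type}, \ie with at most countably many indecomposable MCM modules. It has been a long-standing conjecture that there are no other Gorenstein rings of countable type, \cf \cite{LeuschkeWiegand12} for background and \cite{Stone14} for results on graded rings. Theorem~\ref{thm:B} reduces it to dimension at most two, where short direct arguments apply.

\begin{corx}[=Corollary~\ref{cor:countable}] \label{cor:E}
A complex Gorenstein local ring of countable type is a hypersurface. Hence it is regular, simple, or of type $A_\infty$ or $D_\infty$.
\end{corx}

We do not treat non-Gorenstein rings of dimension at least three. Nor do we draw the boundary between tame and wild for non-normal surfaces and their suspensions.

\section{Notation}

We fix an infinite field $k$. In section~\ref{s:classification}, it is the field $\C$. By a {\em local ring} we mean a commutative noetherian complete local $k$-algebra $(R,\fm)$ with residue field $k$. It is a {\em hypersurface} if its embedding dimension is at most $\dim R+1$. Modules over $R$ are finitely generated. We write $\frk Y$ for the rank of a maximal free direct summand of a module $Y$. Unadorned tensor products are over $k$, and $\Si$ denotes the shift functor. We write $\La$ for the free algebra $k\langle t_1,t_2,t_3\rangle$ and put $t_0=1$. Modules over free algebras are finite-dimensional left modules.

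\section{Preliminaries}

\subsection{Singularity categories} \label{ss:sg}

Let $R$ be a Gorenstein local ring of dimension $d$. The category $\sg R$ is Krull--Schmidt. We denote its morphism spaces by $\sHom$. For an MCM module $Y$ and any module $N$, the space $\sHom(Y,N)$ is the quotient of $\Hom_R(Y,N)$ by the maps factoring through free modules, and $\sHom(Y,\Si N)$ is $\Ext^1_R(Y,N)$, \cf \cite{Buchweitz21}. In particular, we have
\begin{equation} \label{eq:frk}
\dim\Hom_R(Y,k)=\dim\sHom(Y,k)+\frk Y \: .
\end{equation}

The syzygies of $k$ are locally free on the punctured spectrum. So Auslander's duality applies to the object $k$ even if the singularity is not isolated, \cf \cite{Auslander78} or Lemma~3.10 of \cite{Yoshino90}. It provides a linear form $\tau$ on $\sHom(k,\Si^{d-1}k)$ such that
\begin{equation} \label{eq:duality}
\sHom(Y,\Si^{d-1}k)\times\sHom(k,Y)\longrightarrow k \: , \quad (a,b)\longmapsto\tau(a\circ b)
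\end{equation}
is a perfect pairing of finite-dimensional spaces for each object $Y$. By (\ref{eq:frk}) and (\ref{eq:duality}), we have
\begin{equation} \label{eq:nonvanishing}
\sHom(k,Y)\neq 0 \quad\mbox{for each non-zero object $Y$ of $\sg R$.}
\end{equation}

If $R=Q/(g)$ for a power series ring $Q$, we identify $\sg R$ with the homotopy category of matrix factorizations of $g$, \cf \cite{Eisenbud80}. Suppose that $k=\C$. We use the following results of Kn\"orrer \cite{Knoerrer87}, \cf also Chapter~8 of \cite{LeuschkeWiegand12}. The singularity categories of $g$ and $g+w_1^2+w_2^2$ are triangle equivalent. There are triangle functors $Y\mapsto Y^\sharp$ from the singularity category of $g$ to that of $g+w^2$ and $Z\mapsto Z^\flat$ in the opposite direction, and we have $Y^{\sharp\flat}\simeq Y\oplus\Si Y$. If $Y$ is indecomposable and not isomorphic to $\Si Y$, then $Y^\sharp$ is indecomposable.

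\subsection{Representation type} \label{ss:type}

We say that an assignment $M\mapsto F(M)$ between the objects of two additive categories is {\em strict} if it takes indecomposable objects to indecomposable objects and non-isomorphic objects to non-isomorphic objects. A Cohen--Macaulay local ring $R$ is {\em wild} if there is a finitely generated $R$-$k\langle s,t\rangle$-bimodule $\mathcal{M}$, free over $k\langle s,t\rangle$, such that $M\mapsto\mathcal{M}\ten_{k\langle s,t\rangle}M$ is a strict functor with values in MCM modules. Such a family then exists over every finitely generated algebra. We refer to \cite{DrozdGreuel93, DGK03} for this and for the precise definition of tameness, which does not enter our proofs.

All our families consist of self-extensions of a single object. A {\em datum} in a $k$-linear triangulated category is an object $X$ together with morphisms $\eta_0,\ldots,\eta_3\colon X\to\Si X$. For a $\La$-module $M$, we put $\eta_M=\sum_{j=0}^3\eta_j\ten t_j$ and choose a triangle
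\begin{equation} \label{eq:triangle}
\begin{tikzcd}
X\ten M \arrow{r}{i} & X(M) \arrow{r}{p} & X\ten M \arrow{r}{\eta_M} & \Si X\ten M \: .
\end{tikzcd}
\end{equation}
Up to isomorphism, the object $X(M)$ is additive in $M$ and its formation commutes with $k$-linear triangle functors. The datum is {\em wild} if $M\mapsto X(M)$ is strict. It is {\em asymmetric} if $X(M)$ is not isomorphic to $\Si X(N)$ for any non-zero $M$ and $N$.

Similarly, given an MCM module $X$ and classes $\eta_j\in\Ext^1_R(X,X)$, we write $X(M)$ for the extension of $X\ten M$ by itself with class $\eta_M$. We represent the $\eta_j$ by maps from the first syzygy of $X$ to $X$ and construct $X(M)$ as a pushout. Then $M\mapsto X(M)$ is the exact functor given by a bimodule which is an extension of $X\ten\La$ by itself. If it is strict, then $R$ is wild.

A {\em detector} for an assignment $F$ defined on $\La$-modules is a family of additive maps
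\[
\rho\colon\Hom(F(M),F(N))\longrightarrow\Hom_\La(M,N)
\]
which respects compositions and identities and annihilates no non-zero idempotent. If a detector exists, then $F$ is strict. Indeed, the map $\rho$ takes isomorphisms to isomorphisms. Moreover, if $M$ is indecomposable and $e$ is an idempotent endomorphism of $F(M)$, then $\rho$ annihilates $e$ or $1-e$. The following lemma is standard.

\begin{lemma} \label{lem:brick}
Let $(X,\eta)$ be a datum such that $\End(X)=k$, $\Hom(X,\Si^{-1}X)=0$, and the $\eta_j$ are linearly independent. Then $M\mapsto X(M)$ has a detector.
\end{lemma}

\begin{proof}
Let $\phi\colon X(M)\to X(N)$ be a morphism. We have $p\phi i=1\ten h$ for a linear map $h$. The coefficient of $\eta_0$ in the equality $\eta_N\circ(1\ten h)=0$ shows that $h=0$. So $\phi$ is part of a morphism of triangles $(1\ten\alpha,\phi,1\ten\beta)$. Comparing the coefficients of the $\eta_j$ we get $\alpha t_j=t_j\beta$ for all $j$. Thus $\alpha=\beta$ and this map is $\La$-linear. It is determined by $\phi$ since $\Hom(X,\Si^{-1}X)$ vanishes. Put $\rho(\phi)=\alpha$. If $M=N$ and $\alpha=0$, then $\phi$ factors through $p$ and $p\phi=0$, so that $\phi^2=0$.
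\end{proof}

The module $X(M)$ may have free summands, which the singularity category does not see. The next lemma removes them.

\begin{lemma} \label{lem:stable}
Let $R$ be a Gorenstein local ring. If $\sg R$ has a wild datum, then $R$ is wild.
\end{lemma}

\begin{proof}
We represent the datum by an MCM module $X$ without free summands and classes $\eta_j\in\Ext^1_R(X,X)$. Let $P_j\colon\sHom(X,\Si^{-1}k)\to\sHom(X,k)$ be induced by $\eta_j$. We apply $\Hom_R(?,k)$ and $\sHom(?,k)$ to the extension defining $X(M)$ and compare the two long exact sequences. By (\ref{eq:frk}), the number $\frk X(M)$ is the rank of $P_M=\sum_j P_j\ten t_j^*$, where $t_j^*$ is the transpose of the action of $t_j$ on $M$.

For $\lambda\in k^3$, let $k_\lambda$ be the corresponding one-dimensional $\La$-module. Choose $\lambda$ such that the rank $c$ of $P=P_{k_\lambda}$ is maximal. Then $P_1$, $P_2$, $P_3$ map the kernel of $P$ to its image, since otherwise some $P+aP_j$ with $a\in k$ would have larger rank. Write $X(k_\lambda)=Y\oplus R^c$.

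For a $k\langle s,t\rangle$-module $M$, let $\widetilde{M}$ be the $\La$-module $M\oplus M$ on which $t_j$ acts by
\[
\begin{pmatrix}\lambda_j & v_j\\ 0&\lambda_j\end{pmatrix}, \quad\mbox{where } (v_1,v_2,v_3)=(1,s,t) \: .
\]
The homomorphisms $\widetilde{M}\to\widetilde{N}$ are the upper triangular matrices whose two diagonal entries equal the same homomorphism $M\to N$. So $M\mapsto\widetilde{M}$ is strict. By the choice of $\lambda$, the map $P_{\widetilde{M}}$ has rank $2c\dim M$.

The module $\widetilde{M}$ is a self-extension of $k_\lambda\ten M$ with class $\sum_j\varepsilon_j\ten v_j$, where the classes $\varepsilon_j\in\Ext^1_\La(k_\lambda,k_\lambda)$ do not depend on $M$. The exact functor $X(?)$ takes $\varepsilon_j$ to a class $\theta_j$ in
\[
\Ext^1_R(Y\oplus R^c,Y\oplus R^c)=\Ext^1_R(Y,Y) \: .
\]
Therefore, we have $X(\widetilde{M})\simeq F(M)\oplus R^{2c\dim M}$, where $F(M)$ is the self-extension of $Y\ten M$ with class $\sum_j\theta_j\ten v_j$. It follows that $F(M)$ has no free summand. Since $F$ is strict as a functor to $\sg R$, it is strict as a functor to MCM modules. As above, it is given by a bimodule of the required kind.
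\end{proof}

\begin{lemma} \label{lem:suspension}
Let $k=\C$ and let $g$ be a power series whose singularity category has an asymmetric wild datum. Then the hypersurface defined by $g+w_1^2+\cdots+w_s^2$ is wild for all $s\geq 0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:stable} and Kn\"orrer periodicity, it suffices to show that $M\mapsto X(M)^\sharp$ is strict. If $M$ is indecomposable, then so is $X(M)^\sharp$, by asymmetry. An isomorphism $X(M)^\sharp\simeq X(N)^\sharp$ yields
\[
X(M)\oplus\Si X(M)\simeq X(N)\oplus\Si X(N) \: .
\]
We decompose $M$ and $N$ into indecomposable modules. By asymmetry and the Krull--Schmidt property, we get $X(M)\simeq X(N)$ and hence $M\simeq N$.
\end{proof}

\section{Stable cohomology as a square-zero extension}

In this section, we let $R$ be a Gorenstein local ring of dimension $d$ which is not a hypersurface. Let $F$ be the minimal free resolution of $k$ and $\beta_n=\dim\ce^n$ the rank of $F_n$. The product of $a\in\hce^m$ and $b\in\hce^n$ is $ab=\Si^n a\circ b$. By (\ref{eq:duality}), the pairing $(a,b)\mapsto\tau(ab)$ between $\hce^n$ and $\hce^{d-1-n}$ is perfect for all $n$.

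We use two facts from \cite{Avramov98}. First, the sequence $(\beta_n)$ is unbounded, because $R$ is not a hypersurface, \cf section~8.1 there. Second, by section~10 there, the algebra $\ce$ is the enveloping algebra of a graded Lie algebra whose component of degree $2$ is non-zero. We fix a non-zero element $\zeta$ of this component. By the Poincar\'e--Birkhoff--Witt theorem, left and right multiplication by $\zeta$ are injective on $\ce$.

\subsection{Factorizations through shifts of the residue field}

The following lemma is the only place where we use that $R$ is not a hypersurface. For the empty sum, it recovers Martsinkovsky's theorem \cite{Martsinkovsky96} that $\ce\to\hce$ is injective. From now on, we view $\ce$ as a subalgebra of $\hce$.

\begin{lemma} \label{lem:factorization}
A non-zero element $u$ of $\ce^n$ does not factor in $\sg R$ through a finite direct sum of objects $\Si^m k$ with $m>n$.
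\end{lemma}

\begin{proof}
Let $P$ be the subcomplex of $F$ with the components $F_0,\ldots,F_n$. Since it is perfect, the functor $?\ten_R P$ acts on $\sg R$. Since $F$ is minimal, we have
\[
k\ten_R P=\bigoplus_{j=0}^n\Si^j k^{\beta_j} \: .
\]
Consider the composed morphism
\[
\begin{tikzcd}
v\colon k\ten_R P \arrow{r}{u\ten 1} & \Si^n k\ten_R P \arrow{r} & \Si^n k
\end{tikzcd}
\]
in $\mathcal{D}^b(\mod R)$, where the second arrow is induced by the augmentation $P\to k$. If we represent $u$ by a chain map $F\to\Si^n k$, then $v$ is represented by the composition
\[
F\ten_R P\longrightarrow F\ten_R k\longrightarrow\Si^n k \: .
\]
The first map is bijective on the $n$th homology, because it is quasi-isomorphic to the inclusion of $k\ten_R P$ into $k\ten_R F$. The second one is non-zero on the $n$th homology, because $u\neq 0$. So the restriction of $v$ to some summand $\Si^n k$ of $k\ten_R P$ is an isomorphism.

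Now suppose that $u$ factors through a sum $Y$ as in the statement. Then $\Si^n k$ is a direct summand of $Y\ten_R P$ in $\sg R$. Thus $k$ is a direct summand of a finite sum of objects $\Si^m k$ with $m>0$. By the Krull--Schmidt property, each indecomposable summand of $k$ is isomorphic to a positive shift of an indecomposable summand of $k$. There are only finitely many of them. By iterating we see that each is a shift of a $\Si$-periodic object and hence is $\Si$-periodic. So $k$ is $\Si$-periodic in $\sg R$. This contradicts the unboundedness of the $\beta_n$.
\end{proof}

\subsection{The square-zero ideal}

We now combine the lemma with Calabi--Yau duality.

\begin{theorem} \label{thm:structure}
Let $R$ be a Gorenstein local ring of dimension $d$ which is not a hypersurface. Put $\ci=\{a\in\hce\mid a\,\hce^{<0}=0\}$.
\begin{itemize}
\item[a)] The subspace $\ci$ is a two-sided ideal. We have $\hce=\ce\oplus\ci$ and $\ci^2=0$.
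\item[b)] The pairings $\ci^n\times\ce^{d-1-n}\to k$ and $\ce^{d-1-n}\times\ci^n\to k$ given by $\tau$ are perfect. In particular, we have $\ci^n=0$ for all $n\geq d$.
\item[c)] We have $\zeta\ci=\ci=\ci\zeta$.
\end{itemize}
\end{theorem}

\begin{proof}
a) Since $R$ is Gorenstein, there is a quasi-isomorphism $F\to\Si^d\Hom_R(F,R)$. Its cocone is a complete resolution of $k$, whose $n$th component has rank $\beta_n+\beta_{d-1-n}$. Hence we have
\begin{equation} \label{eq:bound}
\dim\hce^n\leq\beta_n+\beta_{d-1-n} \: .
\end{equation}
Let $\cn$ be the right ideal $\hce^{<0}\hce$. By Lemma~\ref{lem:factorization}, we have $\cn\cap\ce=0$. By duality, an element $a$ of degree $n$ lies in $\ci$ if and only if $\tau(a\,\cn^{d-1-n})=0$. This gives
\begin{equation} \label{eq:lower}
\dim\ci^n=\dim\hce^{d-1-n}-\dim\cn^{d-1-n}\geq\beta_{d-1-n} \: .
\end{equation}
It also gives $\ci^n=0$ for $n\geq d$, since $\cn$ contains $\hce^{<0}$.

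Clearly $\ci$ is a left ideal. So each of its elements is annihilated on the left by a power of $\zeta$, and thus $\ci\cap\ce=0$. It follows that $\hce=\ce\oplus\ci$ and that equality holds in (\ref{eq:bound}) and (\ref{eq:lower}). Moreover, the subspace $\ci$ consists of all the elements annihilated on the left by a power of $\zeta$. So it is also a right ideal. It contains $\hce^{<0}$ because $\ce^{<0}=0$, and hence it contains $\cn$. The two equalities show that $\cn^n$ and $\ci^n$ both have dimension $\beta_{d-1-n}$. We conclude that $\ci=\cn$ and $\ci^2=\ci\,\hce^{<0}\hce=0$.

b) Since $\ci^2=0$ and the pairing on $\hce$ is perfect, each of the two pairings embeds $\ci^n$ into the dual of $\ce^{d-1-n}$. These spaces have the same dimension.

c) By part~b), right and left multiplication by $\zeta$ on $\ci$ are the transposes of left and right multiplication by $\zeta$ on $\ce$, which are injective.
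\end{proof}

\subsection{Self-extensions of the residue field}

Lemma~\ref{lem:brick} does not apply to the object $k$ of $\sg R$. The difficulty is that a morphism between two extensions need not respect the triangles~(\ref{eq:triangle}). For extensions in $\ci^1$, part~c) of Theorem~\ref{thm:structure} lets us correct this by a morphism which is invisible in degree $d$.

\begin{proposition} \label{prop:residue field}
Put $X=k$ and let $\eta_0,\ldots,\eta_3$ be linearly independent elements of $\ci^1$. Then $(X,\eta)$ is a wild datum in $\sg R$.
\end{proposition}

\begin{proof}
We construct a detector. Let $M$ and $N$ be $\La$-modules and put $A=X\ten M$ and $B=X\ten N$. We view morphisms between shifts of $A$ and $B$ as matrices over $\hce$. Let $H$ be the functor $\sHom(k,\Si^d\,?)$. Since $\ci$ is an ideal which vanishes in degrees at least $d$, the triangle~(\ref{eq:triangle}) gives an exact sequence
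\begin{equation} \label{eq:H}
\begin{tikzcd}
0 \arrow{r} & \ce^d\ten M \arrow{r} & H(X(M)) \arrow{r} & \ce^d\ten M \arrow{r} & 0 \: .
\end{tikzcd}
\end{equation}

Let $\phi\colon X(M)\to X(N)$ be a morphism and put $h=p\phi i\colon A\to B$. Its entries lie in $\hce^0=k\oplus\ci^0$. Let $h_0$ be its scalar part. From $\eta_N h=0$ and $\ci^2=0$ we get $\eta_N h_0=0$, and the coefficient of $\eta_0$ shows that $h_0=0$. So $h$ has its entries in $\ci^0$.

We claim that there is a morphism $\psi\colon X(M)\to X(N)$ with $p\psi i=h$ and $H(\psi)=0$. Fix a positive even integer $m\geq d$. We write $z$ for any of the morphisms $\Si^l A\to\Si^{l+m}A$ and $\Si^l B\to\Si^{l+m}B$ given by $\zeta^{m/2}$. By part~c) of Theorem~\ref{thm:structure}, we have $\eta_M=ze$ and $\eta_N=e'z$ for matrices $e$ and $e'$ over $\ci$. These factorizations yield morphisms of triangles
\[
\begin{tikzcd}
A \arrow{r}{i} \arrow[equal]{d} & X(M) \arrow{r}{p} \arrow{d}{a} & A \arrow{r}{\eta_M} \arrow{d}{e} & \Si A \arrow[equal]{d} \\
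A \arrow{r}{j} & L \arrow{r}{q} & \Si^{1-m}A \arrow{r}{z} & \Si A
\end{tikzcd}
\]
and
\[
\begin{tikzcd}
\Si^{m-1}B \arrow{r}{j'} \arrow{d}{\Si^{-1}e'} & L' \arrow{r}{q'} \arrow{d}{b} & B \arrow{r}{z} \arrow[equal]{d} & \Si^m B \arrow{d}{e'} \\
B \arrow{r}{i} & X(N) \arrow{r}{p} & B \arrow{r}{\eta_N} & \Si B \mathrlap{\: .}
\end{tikzcd}
\]
The compositions $hz$ and $zh$ have entries in $\ci^m=0$. The vanishing of the first gives $h=\widetilde{h}j$ for some $\widetilde{h}\colon L\to B$. The vanishing of the second then gives $z\widetilde{h}=cq$ for some $c\colon\Si^{1-m}A\to\Si^m B$. The morphism $ce\colon A\to\Si^m B$ also has entries in $\ci^m=0$. Therefore, we have
\[
z\widetilde{h}a=cqa=cep=0 \: ,
\]
so that $\widetilde{h}a=q'g$ for some $g\colon X(M)\to L'$. Put $\psi=bg$. Then we have $p\psi i=q'gi=\widetilde{h}ai=h$. The map $H(z)\colon\ce^d\ten N\to\ce^{d+m}\ten N$ is injective, so $H(j')$ is surjective. But $H(bj')$ vanishes, because $H(\Si^{-1}e')$ takes its values in $\ci^d\ten N=0$. Thus $H(b)=0$, and the claim follows.

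Since $p(\phi-\psi)i=0$, there is a morphism of triangles $(\alpha,\phi-\psi,\beta)$. Let $\alpha_0$ and $\beta_0$ be the scalar parts of $\alpha$ and $\beta$. The equality $\Si\alpha\circ\eta_M=\eta_N\circ\beta$ and the vanishing of $\ci^2$ give $\alpha_0t_j=t_j\beta_0$ for all $j$. So $\alpha_0=\beta_0$ and this map is $\La$-linear. The map $H(\phi)=H(\phi-\psi)$ is compatible with the sequences~(\ref{eq:H}) and induces $1\ten\alpha_0$ on both outer terms. Hence $\rho(\phi)=\alpha_0$ depends only on $\phi$, and $\rho$ respects sums, compositions and identities.

Finally, let $\phi$ be an idempotent with $\rho(\phi)=0$. Then $H(\phi)=H(\phi)^2=0$. So $H$ vanishes on the image of $\phi$, and (\ref{eq:nonvanishing}) shows that $\phi=0$.
\end{proof}

\begin{theorem} \label{thm:nonhypersurface}
Let $R$ be a Gorenstein local ring of dimension $d\geq 3$ which is not a hypersurface. Then $R$ is wild.
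\end{theorem}

\begin{proof}
Let $n\geq d+2$ be the embedding dimension of $R$. The minimal resolution of $k$ contains the Koszul complex on $n$ generators of $\fm$ as a degreewise direct summand. By part~b) of Theorem~\ref{thm:structure}, we get
\[
\dim\ci^1=\beta_{d-2}\geq\binom{n}{d-2}\geq n\geq 5 \: .
\]
The statement follows from Proposition~\ref{prop:residue field} and Lemma~\ref{lem:stable}.
\end{proof}

\section{The representation type of hypersurfaces and surfaces} \label{s:classification}

From now on, the ground field is $\C$. We first treat hypersurfaces of large corank and normal surfaces, and then assemble the classification.

\subsection{Hypersurfaces of corank at least four}

For a hypersurface, the algebra $\hce$ is periodic and the ideal $\ci$ is not available. We replace it with a weight filtration on the Koszul matrix factorization, whose endomorphism algebra is studied in \cite{Dyckerhoff11}.

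\begin{proposition} \label{prop:corank}
Let $Q=\C[[x_1,\ldots,x_r]]$ with maximal ideal $\fn$, where $r\geq 4$. Let $g$ be a non-zero element of $\fn^3$. Then the singularity category of $Q/(g)$ has an asymmetric wild datum.
\end{proposition}

\begin{proof}
Write $g=\sum_i x_ig_i$ and $g_j=\sum_i g_{ji}x_i$ with $g_i\in\fn^2$ and $g_{ji}\in\fn$. Let $X$ be the exterior algebra over $Q$ on odd generators $\theta_1,\ldots,\theta_r$, and let $\partial_i$ be the contraction dual to $\theta_i$. The operator $\delta=\sum_i(x_i\partial_i+g_i\theta_i)$ makes $X$ into a matrix factorization of $g$. The differential $[\delta,?]$ of the algebra $A=\End_Q(X)$ maps $\theta_i$ to $x_i$ and $\partial_j$ to $g_j$. So the elements $\xi_j=\partial_j-\sum_i g_{ji}\theta_i$ are odd cycles. Let $\eta_0,\ldots,\eta_3$ be the products $\xi_a\xi_b\xi_c$ with $1\leq a<b<c\leq 4$. Then $X(M)$ is the module $X\ten(M\oplus M)$ with the differential
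\[
\begin{pmatrix}\delta&\eta_M\\0&\delta\end{pmatrix}.
\]

We give $x_i$, $\theta_i$, $\partial_i$ the weights $2$, $-1$, $1$, respectively. Then $A$ is the product of its weight spaces $A_w$, $w\geq -r$, and the parity of $A_w$ is that of $w$. The elements $\delta$ and $\eta_j$ have weight at least $3$. Denote their components of weight $3$ by $\bar{\delta}$ and $\bar{\eta}_j$.

Consider the complex $\bigoplus_w A_w$ with the differential $[\bar{\delta},?]$. We write its elements in the basis of monomials $x^a\theta_I\partial_J$ and filter it by the size of $J$. The associated graded differential is the Koszul differential $\theta_i\mapsto x_i$, whose homology is spanned by the $\partial_J$. Hence the homology of our complex vanishes in negative weights and is spanned by $1$ in weight $0$. All boundaries vanish modulo $\fn$. So the class of $1$ is non-zero and the classes of the $\bar{\eta}_j$ are linearly independent. Let $\bar{A}$ be the dg algebra whose component of degree $n$ is $A_{3n}$. We have shown that Lemma~\ref{lem:brick} applies to the datum $(\bar{A},\bar{\eta})$ in $\per\bar{A}$. Let $\bar{\rho}$ be the resulting detector.

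The differential $D$ of $\Hom_Q(X(M),X(N))$ raises weights by at least $3$. Its leading part $\bar{D}$ defines an iterated extension of copies of the above complex, so it has no homology in negative weights. By successively removing components of lowest weight we obtain the following statement.
\begin{itemize}
\item[$(*)$] If $w\leq 0$ and $D\phi$ has weight at least $w+3$, then $\phi$ is the sum of a boundary and an element of weight at least $w$.
\end{itemize}
By $(*)$ for $w=0$, each morphism $X(M)\to X(N)$ in the homotopy category has a representative $\phi$ of weight at least $0$. Its component of weight $0$ defines a morphism $\bar{\phi}\colon\bar{A}(M)\to\bar{A}(N)$. By $(*)$ for $w=-3$, the homotopy class of $\bar{\phi}$ does not depend on the representative. This construction respects sums, compositions and identities. Put $\rho(\phi)=\bar{\rho}(\bar{\phi})$.

Let $\phi$ be an idempotent in the homotopy category with $\rho(\phi)=0$. Then $\bar{\phi}$ is null-homotopic, so $\phi$ has a representative of positive weight. Thus $\phi=\phi^{r+1}$ has a representative of weight greater than $r$. Such a map vanishes modulo $\fn$. So the image $Z$ of $\phi$ is a matrix factorization for which $Z\ten_Q\C$ is acyclic, and hence $Z$ is contractible. Therefore, the map $\rho$ is a detector.

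Finally, an odd morphism has a representative of weight at least $1$, again by $(*)$. So $\rho$ annihilates any composition of two odd morphisms. It follows that there is no odd isomorphism between $X(M)$ and $X(N)$ if $M\neq 0$, \ie the datum is asymmetric.
\end{proof}

\subsection{Normal surface singularities}

Let $R$ be a normal local ring of dimension two and $U_R$ its punctured spectrum. By Theorem~3.8 of \cite{Artin69}, the ring $R$ is the completion of an algebraic surface singularity. We denote its link by $\mathrm{Lk}(R)$. A connected finite cover of the link is the link of a finite normal extension $S$ of $R$ such that $U_S\to U_R$ is \'etale.

\begin{lemma} \label{lem:cover}
If $R$ is not log canonical, then there is such an extension $S$ which is Galois, whose Galois group acts faithfully on $H^1(\mathrm{Lk}(S),\Q)$, and for which this space has dimension at least $7$.
\end{lemma}

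\begin{proof}
The link is an irreducible graph manifold \cite{Neumann81}. Such a manifold is finitely covered by $S^3$ or by a torus bundle over the circle, or else it has finite covers with arbitrarily large first Betti number. For Seifert manifolds, this follows by considering covers of the base orbifold. For manifolds containing an incompressible torus, it is a theorem of Kojima \cite{Kojima87} and Luecke \cite{Luecke88}.

A normal surface singularity whose link is $S^3$ is smooth \cite{Mumford61}. One whose link is a torus bundle is simple elliptic or a cusp \cite{Wagreich72, Neumann81}. So in the first two cases, the ring $R$ has a log canonical finite extension which is \'etale in codimension one. Then $R$ is log canonical by Proposition~5.20 of \cite{KollarMori98}. Hence we are in the third case.

Choose a cover with first Betti number at least $7$. This number does not decrease when we pass to the Galois closure. It does not change when we then divide by the kernel of the action of the Galois group on the first rational cohomology.
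\end{proof}

As in \cite{Esnault85, Kahn89}, we obtain MCM modules from vector bundles on a resolution. Our bundles are self-extensions of a numerically trivial line bundle.

\begin{theorem} \label{thm:surfaces}
Let $R$ be a normal local ring of dimension two which is not log canonical. Then $R$ is wild. If moreover $R$ is Gorenstein, then $\sg R$ has an asymmetric wild datum.
\end{theorem}

\begin{proof}
Let $S$ be as in Lemma~\ref{lem:cover} and let $G$ be its Galois group. Let $Y\to\Spec S$ be a $G$-equivariant resolution whose reduced exceptional curve $E$ has simple normal crossings. The curve $E$ is connected. Since its intersection form is negative definite, we have an equivariant isomorphism $H^1(E,\Q)\simeq H^1(\mathrm{Lk}(S),\Q)$. The group of line bundles of multidegree zero on $E$ is
\[
\Pic^0(E)=H^1(E,\co_E)/H^1(E,\Z) \: ,
\]
where $H^1(E,\Z)$ is embedded as a discrete subgroup. So $G$ acts faithfully on $\Pic^0(E)$, and $H^1(E,\co_E)$ has dimension at least $4$.

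We use the following vanishing theorem: if $\mathcal{L}$ is a nef line bundle on $Y$, then $H^1(Y,\omega_Y\ten\mathcal{L})=0$, \cf Theorem~10.4 of \cite{Kollar13}. Let $L$ be any numerically trivial line bundle on $Y$. By local duality, we get $H^1_E(Y,L)=0$. Consequently, we have
\begin{equation} \label{eq:extension}
H^0(Y,\mathcal{F})=H^0(U_S,\mathcal{F})
\end{equation}
for each iterated extension $\mathcal{F}$ of numerically trivial line bundles. Fix a $G$-invariant effective divisor $Z$ with support $E$ such that $-Z-K_Y$ is nef. Then $H^1(Y,L(-Z))$ vanishes, so that
\begin{equation} \label{eq:restriction}
H^1(Y,L)=H^1(Z,L|_Z) \: .
\end{equation}

We now choose $L$. The group $\Pic^0(Z)$ is a smooth connected algebraic group with Lie algebra $H^1(Z,\co_Z)$. The restriction maps from $\Pic(Y)$ to $\Pic(Z)$ and from $\Pic^0(Z)$ to $\Pic^0(E)$ are surjective, because $E$ is a curve and $S$ is complete. If $L|_Z$ lies in a suitable dense open subset of $\Pic^0(Z)$, then
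\begin{itemize}
\item[i)] the line bundles $\sigma^*L|_E$, $\sigma\in G$, are pairwise non-isomorphic, and
\item[ii)] each $\theta\in H^1(Y,\co_Y)$ induces the zero map $H^0(Y,L)\to H^1(Y,L)$.
\end{itemize}
Indeed, condition~i) is general since the action on $\Pic^0(E)$ is faithful. For ii), consider the open subset where $h^0(Z,L|_Z)$ is minimal. Over it, the cohomology of an \'etale local universal bundle is locally free and commutes with base change. So each section of $L|_Z$ extends to each first order deformation of $L|_Z$. This means that $\theta$ induces the zero map $H^0(Z,L|_Z)\to H^1(Z,L|_Z)$, and ii) follows from (\ref{eq:restriction}).

Choose $\theta_0,\ldots,\theta_3$ in $H^1(Y,\co_Y)=\Ext^1_Y(L,L)$ with linearly independent images in $H^1(E,\co_E)$. Let $L(M)$ be the self-extension of $L\ten M$ with class $\sum_j\theta_j\ten t_j$. By (\ref{eq:extension}), the $S$-module $X=H^0(Y,L)$ is reflexive. We view it as an MCM module over $R$. By ii), the extensions $\theta_j$ remain exact on global sections. So they define classes $\eta_j\in\Ext^1_R(X,X)$, and we have
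\[
X(M)\simeq H^0(Y,L(M)) \: .
\]

Let us construct a detector. Let $\phi\colon X(M)\to X(N)$ be an $R$-linear map. We restrict it to $U_R$ and pull it back along the $G$-torsor $U_S\to U_R$. This gives a $G$-equivariant map
\[
\phi_Y\colon\bigoplus_{\sigma\in G}\sigma^*L(M)\longrightarrow\bigoplus_{\sigma\in G}\sigma^*L(N)
\]
over $U_S$, which extends uniquely to $Y$ by (\ref{eq:extension}). A non-zero map between line bundles of multidegree zero on the connected reduced curve $E$ is an isomorphism. So by i), the restriction of $\phi_Y$ to $E$ is diagonal. Let $\phi_E\colon L(M)|_E\to L(N)|_E$ be its entry at $\sigma=1$. Lemma~\ref{lem:brick} applies to the datum formed by $L|_E$ and the $\theta_j|_E$ in the derived category of $E$. Let $\rho(\phi)$ be the image of $\phi_E$ under the resulting detector. Then $\rho$ respects sums, compositions and identities. If $\phi$ is an idempotent with $\rho(\phi)=0$, then $\phi_E=0$. By equivariance, the idempotent $\phi_Y$ vanishes on $E$. Since its rank is constant, it vanishes on $Y$, and so $\phi=0$. Thus $\rho$ is a detector and $R$ is wild.

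Now suppose that $R$ is Gorenstein. For an indecomposable $M$, the module $X(M)$ is indecomposable of rank at least two. So no $X(M)$ has a free summand, and $(X,\eta)$ is a wild datum in $\sg R$. It remains to make it asymmetric. Rational Gorenstein singularities are canonical, so $R$ is not rational. Since $Y/G$ has rational singularities, the space
\[
H^1(Z,\co_Z)^G=H^1(Y,\co_Y)^G=H^1(Y/G,\co_{Y/G})
\]
is non-zero. Hence the endomorphism $\nu(L)=\bigotimes_\sigma\sigma^*L$ of $\Pic^0(Z)$ has an image of positive dimension. This image has only countably many torsion points. So we may require in addition that $\nu(L)$ has infinite order. By negative definiteness, the numerically trivial line bundles on $Y$ inject into $\Pic(U_S)$. The determinant of $X|_{U_R}$ pulls back to $\nu(L)|_{U_S}$. Therefore, the class $[X]$ of $X$ in the divisor class group of $R$ has infinite order. Such classes are additive on exact sequences and vanish on free modules. We get
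\[
[X(M)]=2\dim M\cdot[X] \quad\mbox{and}\quad [\Si X(N)]=-2\dim N\cdot[X] \: .
\]
These classes differ if $M$ and $N$ are non-zero.
\end{proof}

Quotient surface singularities have finite type \cite{Herzog78}, and the other log canonical ones are tame \cite{Kahn89, DGK03}. So the theorem determines the type of every normal surface singularity.

\subsection{Gorenstein isolated singularities}

A hypersurface of dimension $d\geq 2$ is of {\em type $T_{pqr}$} if it is defined by $g(x,y,z)+w_1^2+\cdots+w_{d-2}^2$, where $g$ defines a simple elliptic or a cusp singularity. It is {\em simple} if it has such an equation where $g$ defines a rational double point.

\begin{theorem} \label{thm:trichotomy}
Let $R$ be a non-regular Gorenstein local ring of dimension $d\geq 2$ with an isolated singularity.
\begin{itemize}
\item[a)] If $R$ is a simple hypersurface singularity, then it has finite type.
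\item[b)] If $R$ is a simple elliptic or cusp surface singularity, or a hypersurface of type $T_{pqr}$, then it is tame.
\item[c)] In all other cases, the ring $R$ is wild.
\end{itemize}
\end{theorem}

\begin{proof}
Part~a) is proved in \cite{Knoerrer87} and part~b) in \cite{Kahn89, DGK03}. For part~c), recall that a Gorenstein log canonical surface singularity is a rational double point, a simple elliptic singularity or a cusp, \cf Chapter~4 of \cite{KollarMori98}. So if $d=2$, the statement follows from Theorem~\ref{thm:surfaces}.

Let $d\geq 3$. By Theorem~\ref{thm:nonhypersurface}, we may assume that $R$ is a hypersurface. By the splitting lemma, it is defined by
\[
g(x_1,\ldots,x_r)+w_1^2+\cdots+w_s^2 \: ,
\]
where $g$ has order at least three. If $r\geq 4$, then $R$ is wild by Proposition~\ref{prop:corank} and Lemma~\ref{lem:suspension}. If $r\leq 3$, we add $3-r$ of the squares to $g$. Then $g$ defines a surface with an isolated singularity, which is normal. It is not log canonical, since $R$ is neither simple nor of type $T_{pqr}$. So $R$ is wild by Theorem~\ref{thm:surfaces} and Lemma~\ref{lem:suspension}.
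\end{proof}

\subsection{Gorenstein rings of countable type}

In the last result, the singularity is not assumed to be isolated. The cases of dimension $0$ and $1$ are well-known, and we include them for completeness.

\begin{corollary} \label{cor:countable}
Let $R$ be a Gorenstein local ring of countable type. Then $R$ is a hypersurface. Hence it is regular, simple, or of type $A_\infty$ or $D_\infty$.
\end{corollary}

\begin{proof}
The second statement follows from the first and \cite{BGS87}. Suppose that $R$ is not a hypersurface. We find uncountably many pairwise non-isomorphic MCM modules, which contradicts the assumption. If $d=\dim R\geq 3$, they are provided by Theorem~\ref{thm:nonhypersurface}. If $d=0$, we take the modules $R/I$ with $\fm^2\subseteq I\subseteq\fm$.

In the remaining cases, let $\bar{R}$ be the quotient of $R$ by a minimal reduction of $\fm$. It is an artinian Gorenstein ring of embedding dimension at least two. So its socle is generated by the image of an element $z$ of $\fm^2$, and its length $e$ is at least $4$.

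Let $d=1$ and let $(x)$ be the reduction. Put $B=R[\fm/x]$. The algebra $\bar{B}=B/\fm B=B/xB$ has dimension $e$. For each two-dimensional subspace $W$ of $\bar{B}$ containing a unit, its preimage $I_W$ in $B$ is an MCM module over $R$ with $BI_W=B$. An isomorphism between two such modules is multiplication by a unit of $B$. The subspaces $W$ form a variety of dimension $2e-4$, in which the orbits of $\bar{B}^\times$ have dimension at most $e-1<2e-4$. So there are uncountably many orbits.

Let $d=2$ and let $(x,y)$ be the reduction. By \cite{HunekeLeuschke03}, the singular locus of a Cohen--Macaulay local ring of countable type has dimension at most one. So $R$ is reduced. Each line bundle on the punctured spectrum $U$ is the restriction of an MCM module. Thus it suffices to show that $\Pic(U)$ is uncountable.

Let $Y$ be the integral closure in $U$ of the blow-up of $\fm$. It is finite over the blow-up, and it is covered by the two open subsets where $x$, respectively $y$, generates $\fm\co_Y$. The function $z/xy$ is regular on their intersection. Its class in $H^1(Y,\co_Y)$ is non-zero, because its image in $H^1(U,\co_U)=H^2_\fm(R)$ generates the socle. By the theorem on formal functions, we have $H^1(Z,\co_Z)\neq 0$ for some thickening $Z$ of the exceptional curve. So $\Pic(Z)$ is uncountable. Hence so is $\Pic(Y)$, which surjects onto it.

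It remains to see that the kernel of $\Pic(Y)\to\Pic(U)$ is countable. To a line bundle on $Y$ with a generator over $U$, we assign the orders of this generator along the finitely many exceptional prime divisors of the normalization of $Y$. This assignment is additive. Suppose that all the orders vanish. Then, in a local trivialization, the generator and its inverse are integral over $\co_Y$. By the definition of $Y$, they are regular. So the line bundle is trivial. Thus the kernel is a finitely generated group.
\end{proof}

\end{document}
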